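\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\reg}{\mathrm{reg}_{\mathrm{even}}}
\newcommand{\step}[1]{\medskip\noindent\textbf{#1}}

\title{Optimal packings of Hamilton cycles in Dirac graphs\\ and dense digraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that for all sufficiently large $n$, every graph $G$ with $n$ vertices and minimum degree at least $n/2$ has $\reg(G)/2$ edge-disjoint Hamilton cycles, where $\reg(G)$ is the largest even $r$ for which $G$ has an $r$-factor. This is optimal for every such graph. It settles a conjecture of K\"uhn, Lapinskas and Osthus for large graphs, and removes both error terms from a theorem of Ferber, Krivelevich and Sudakov. Along the way we show that for an absolute constant $\kappa>0$, a large regular graph of even degree $r\ge(1/2-\kappa)n$ has a Hamilton decomposition if and only if it is $r$-edge-connected. We also obtain optimal packings in digraphs with all in- and outdegrees at least $(1/2+o(1))n$.
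\end{abstract}

\section{Introduction}

A cycle which visits all the vertices of a graph is called a \emph{Hamilton cycle}. The usual sufficient conditions for one Hamilton cycle tend to force many edge-disjoint ones, and one would like to know exactly how many. There is a simple obstruction. The union of $m$ edge-disjoint Hamilton cycles is a \emph{$2m$-factor}, that is, a spanning $2m$-regular subgraph. Hence $m\le\reg(G)/2$, where $\reg(G)$ denotes the largest even $r$ such that $G$ has an $r$-factor.

In this paper we show that in large graphs of minimum degree at least $n/2$ there is no other obstruction. Our approach is to choose a largest even factor carefully and then to find a \emph{Hamilton decomposition} of it, a partition of its edges into Hamilton cycles. When the degree of the factor is bounded below $n/2$, we round the fractional factor of least Euclidean norm, and show that the result is a robust expander unless the graph has an almost independent set of size $n/2$. For larger degrees we take a factor of maximum edge-connectivity, and prove a new decomposition theorem which applies to it.

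A graph on $n\ge3$ vertices with $\delta(G)\ge n/2$ is called a \emph{Dirac graph}, after Dirac \cite{Dirac}, who showed that such graphs have a Hamilton cycle. Nash-Williams \cite{NW} found $\lfloor 5n/224\rfloor$ edge-disjoint Hamilton cycles in every Dirac graph. The best bound in terms of $n$ and $\delta(G)$ alone is now known for large $n$. For $\delta(G)\ge(1/2+\eps)n$ it was determined asymptotically by Christofides, K\"uhn and Osthus \cite{CKO} and exactly by K\"uhn, Lapinskas and Osthus \cite{KLO}. The remaining range was settled by Csaba, K\"uhn, Lo, Osthus and Treglown \cite{CKLOT}. For a particular graph this bound can be off by a factor of about two. The following conjecture from \cite{KLO} predicts the answer for every Dirac graph.

\begin{conjecture}\label{conj}
Every Dirac graph $G$ has $\reg(G)/2$ edge-disjoint Hamilton cycles.
\end{conjecture}

For large $n$, K\"uhn and Osthus \cite{KO2} proved the conjecture when $\delta(G)\ge(2-\sqrt2+\eps)n$, where $2-\sqrt2\approx0.586$. Ferber, Krivelevich and Sudakov \cite{FKS} found $(1-\eps)\reg(G)/2$ edge-disjoint Hamilton cycles when $\delta(G)\ge(1/2+\eps)n$. The results of \cite{CKLOT} cover regular graphs and almost bipartite graphs, and the general case is restated there as an open problem. We are not aware of further progress. Our main result proves the conjecture for all large graphs.

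\begin{theorem}\label{main}
There exists $n_0$ such that every graph $G$ on $n\ge n_0$ vertices with $\delta(G)\ge n/2$ contains $\reg(G)/2$ edge-disjoint Hamilton cycles.
\end{theorem}

It is proved in \cite{CKLOT} that every large regular graph of even degree $r\ge\lfloor n/2\rfloor$ has a Hamilton decomposition. A graph of smaller degree may be disconnected. However, the factors we have to deal with may have smaller degree, so we need the following criterion.

\begin{theorem}\label{decomp}
There exists $\kappa>0$ such that for every sufficiently large $n$ the following holds. Suppose that:
\begin{enumerate}[(i)]
\item $R$ is an $r$-regular graph on $n$ vertices, and
\item $r$ is even and $r\ge(1/2-\kappa)n$.
\end{enumerate}
Then $R$ has a Hamilton decomposition if and only if it is $r$-edge-connected.
\end{theorem}

For $r\ge\lfloor n/2\rfloor$ the connectivity condition holds automatically. The new case of Theorem \ref{decomp} is the one in which $R$ is close to two disjoint cliques. This is the hardest case in \cite{CKLOT}, where it is solved, also in terms of the minimum cut, for $r\ge n-2\lfloor n/4\rfloor-1$. We do not use that result. Instead we cut each clique in two and apply the K\"uhn--Osthus theorem on robust outexpanders \cite{KO1}, as a black box, to each of the four parts. We do use the theorems of \cite{CKLOT} on almost bipartite graphs.

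The choice of an expanding factor works for digraphs as well. Let $\delta^\pm(G)$ be the smallest in- or outdegree of a digraph $G$, and let $\mathrm{reg}(G)$ be the largest $r$ for which $G$ has an $r$-factor, meaning a spanning subdigraph with all in- and outdegrees equal to $r$. The next result was proved in \cite{KO2} with $2-\sqrt2$ in place of $1/2$. The constant $1/2$ cannot be lowered, as two disjoint complete digraphs show.

\begin{theorem}\label{directed}
For every $\eps>0$ and every sufficiently large $n$, each digraph $G$ on $n$ vertices with $\delta^\pm(G)\ge(1/2+\eps)n$ contains $\mathrm{reg}(G)$ edge-disjoint directed Hamilton cycles.
\end{theorem}

\step{Definitions and notation:} Digraphs have no loops and at most one edge in each direction between two vertices. Definitions for digraphs are applied to a graph by replacing each edge with two opposite edges. For vertex sets $X,Y$, not necessarily disjoint, $e_G(X,Y)$ is the number of pairs $(x,y)\in X\times Y$ with $xy\in E(G)$. We write $e_G(X)$ for the number of edges inside $X$ and $\overline X$ for the complement of $X$. For a function $w$ on ordered pairs, $w(X,Y)$ is its sum over $X\times Y$.

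The sum $H+F$ is the multigraph in which the edges of $H$ and of $F$ are kept distinct. A \emph{linear forest} is a vertex-disjoint union of paths, each with at least one edge. We say that $H$ \emph{completes} a linear forest $F$ \emph{on} $V$ if $H+F$ is a cycle with vertex set $V$.

A statement which assumes $a\ll b$ holds whenever $a>0$ is small enough in terms of $b$; constants in a hierarchy are chosen from right to left. We write $a=b\pm c$ for $|a-b|\le c$. Throughout, $n$ is sufficiently large.

\section{Tools}

This section contains the results which we quote and the lemmas from which the three theorems are assembled.

\subsection{Probabilistic tools}

We use the inequalities of Hoeffding and Azuma in the following standard forms (see \cite{JLR}).

\begin{lemma}\label{conc}
Let $t>0$.
\begin{enumerate}[(a)]
\item If $X$ is a sum of $k$ independent random variables with values in $[0,2]$, then $\Pr(|X-\mathbb EX|\ge t)\le 2e^{-t^2/(2k)}$.
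\item If $X$ is a function of a uniformly random permutation of $k$ elements, and a transposition changes $X$ by at most $2$, then $\Pr(X\ge\mathbb EX+t)\le e^{-t^2/(8k)}$.
\end{enumerate}
\end{lemma}

\subsection{$r$-factors}

Katerinis \cite{Kat} proved that a Dirac graph has an $r$-factor whenever $rn$ is even and $r\le(n+5)/4$. In particular, large Dirac graphs satisfy
\begin{equation}\label{kat}
\reg(G)\ge n/5 .
\end{equation}
We also need Tutte's factor theorem \cite{Tutte} for even degrees.

\begin{theorem}\label{tutte}
If $d$ is even and $G$ has no $d$-factor, then there are disjoint $S,T\subseteq V(G)$ with
$$\sum_{v\in T}d_{G-S}(v)<d(|T|-|S|)+q,$$
where $q$ is the number of components of $G-S-T$ which send an odd number of edges to $T$.
\end{theorem}

Call a graph on $n$ vertices \emph{$\eps$-extremal} if some set of $\lfloor n/2\rfloor$ vertices spans at most $\eps n^2$ edges.

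\begin{lemma}\label{fewedges}
Let $1/n\ll\xi\ll\kappa,\eps\le1/4$. Suppose that:
\begin{enumerate}[(i)]
\item $G$ is a Dirac graph on $n$ vertices which is not $\eps$-extremal, and
\item $e(G)\le(1/4+\xi)n^2$.
\end{enumerate}
Then $\reg(G)>(1/2-\kappa)n$.
\end{lemma}

\begin{proof}
Let $d$ be the least even integer larger than $(1/2-\kappa)n$ and suppose that $G$ has no $d$-factor. Take $S,T,q$ from Theorem \ref{tutte} and put $D=\sum_{v\in T}d_{G-S}(v)$. Then $T\neq\emptyset$, since otherwise $q=0$. As $q\le n$, we have $|S|\le|T|+4$. Also $D\ge|T|(n/2-|S|)$.

If $|T|\le\kappa n/8$, then $G-S-T$ has minimum degree larger than $n/3$, so $q\le2$. Moreover $D\ge|T|(d+2)$, a contradiction. Hence $|T|>\kappa n/8$.

The nonnegative numbers $d_G(v)-n/2$ sum to at most $2\xi n^2$, so
$$D\ge\sum_{v\in T}d_G(v)-\sum_{v\in S}d_G(v)\ge(|T|-|S|)n/2-2\xi n^2 .$$
Since $n/2-d\ge\kappa n/2$, Tutte's inequality now gives $|T|-|S|\le6\xi n/\kappa$, and then $D\le4\xi n^2/\kappa$. Thus $n/2-|S|\le D/|T|\le32\xi n/\kappa^2$, and so $|T|\ge n/2-33\xi n/\kappa^2$. But $e(T)\le D$. Adding or deleting vertices to make $|T|=\lfloor n/2\rfloor$ shows that $G$ is $\eps$-extremal, a contradiction.
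\end{proof}

The next lemma provides an $r$-factor whose edge distribution is described by one real number per vertex. Put $\phi(t)=\min\{1,\max\{0,t\}\}$.

\begin{lemma}\label{round}
Let $G$ be a graph on a set $V$ of $n$ vertices which has an $r$-factor. Then there are a function $p:V\to\mathbb R$ and an $r$-factor $R$ of $G$ with the following properties, where $w(u,v)=\phi(p(u)+p(v))$ if $uv\in E(G)$ and $w(u,v)=0$ otherwise:
\begin{enumerate}[(a)]
\item $w(v,V)=r$ for every $v\in V$;
\item $|e_R(X,Y)-w(X,Y)|=O(n^{11/6})$ for all $X,Y\subseteq V$, with an absolute implied constant.
\end{enumerate}
\end{lemma}

\begin{proof}
Among all $w\in[0,1]^{E(G)}$ which satisfy (a), take the one minimizing $\frac12\sum_ew(e)^2$. The constraints are linear and feasible, so there are Lagrange multipliers $p(v)$ such that $w$ minimizes $\sum_{uv\in E(G)}\big(\frac12w(uv)^2-(p(u)+p(v))w(uv)\big)$ over the whole cube. Minimizing term by term gives $w(uv)=\phi(p(u)+p(v))$.

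Select each edge $e$ independently with probability $w(e)$. By Lemma \ref{conc}(a) and the union bound, some outcome $Q$ has all degrees $r\pm n^{2/3}$ and satisfies $e_Q(X,Y)=w(X,Y)\pm n^{5/3}$ for all $X,Y$. Let $R$ be an $r$-factor of $G$ for which the symmetric difference $R\triangle Q$ has as few edges as possible. It is enough to show that $e(R\triangle Q)=O(n^{11/6})$. For this we use the known principle that an acyclic flow of small value has few edges (see \cite{KL}).

Color $R-Q$ red and $Q-R$ blue. No cycle alternates in color, since exchanging its red and blue edges would bring $R$ closer to $Q$. By considering a random partition, we find $V=V_1\cup V_2$ such that at every vertex and in each color, half of the edges, up to an error of $n^{2/3}$, go between the parts. Keep only these edges. Direct the red ones from $V_1$ to $V_2$ and the blue ones from $V_2$ to $V_1$. The resulting digraph $D$ is acyclic, has at least $e(R\triangle Q)/2-n^{5/3}$ edges, and satisfies $|d^+(v)-d^-(v)|\le3n^{2/3}$ for all $v$.

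Order the vertices so that all edges of $D$ go forward. At most $3n^{5/3}$ edges leave any initial segment. Cut the order into $\lceil n^{1/6}\rceil$ intervals of almost equal length. Then $O(n^{11/6})$ edges join different intervals, and $O(n^{11/6})$ edges lie inside intervals.
\end{proof}

\subsection{Robust expanders and Hamilton decompositions}

A digraph on $n$ vertices is a \emph{robust $(\nu,\tau)$-expander} (an \emph{outexpander} in \cite{KO1}) if for every set $X$ with $\tau n\le|X|\le(1-\tau)n$, at least $|X|+\nu n$ vertices have at least $\nu n$ inneighbors in $X$.

\begin{fact}\label{sparsepair}
If an $r$-regular digraph on $n$ vertices is not a robust $(\nu,\tau)$-expander, then it has vertex sets $X,Y$ with $\tau n\le|X|=|Y|\le(1-\tau)n$ and $e(X,\overline Y)=e(\overline X,Y)\le2\nu n^2$.
\end{fact}

\begin{proof}
Let $X$ violate the definition. Choose $Y$ of size $|X|$ containing all but at most $\nu n$ of the vertices with at least $\nu n$ inneighbors in $X$. Then $e(X,\overline Y)\le2\nu n^2$. Both $e(X,\overline Y)$ and $e(\overline X,Y)$ equal $r|X|-e(X,Y)$.
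\end{proof}

We quote four results. The first is due to K\"uhn and Osthus; see \cite{KO1} for digraphs and \cite{KO2} for graphs.

\begin{theorem}\label{KO}
For every $\alpha>0$ there is $\tau=\tau(\alpha)>0$ such that for every $\nu>0$ and all sufficiently large $n$ the following holds. Every $r$-regular digraph on $n$ vertices with $r\ge\alpha n$ which is a robust $(\nu,\tau)$-expander has a Hamilton decomposition. The same is true for undirected graphs when $r$ is even.
\end{theorem}

The second is from \cite{KLO}; it is also stated in \cite[Section 1.3]{CKLOT}.

\begin{lemma}\label{tri}
Let $1/n\ll\kappa\ll\nu\ll\tau,\eps<1$, and let $G$ be a graph on $n$ vertices with $\delta(G)\ge(1/2-\kappa)n$. Then $G$ is a robust $(\nu,\tau)$-expander, or is $\eps$-extremal, or has a set $A$ of $\lfloor n/2\rfloor$ vertices with $e(A,\overline A)\le\eps n^2$.
\end{lemma}

A graph on $n$ vertices is \emph{$\beta$-bipartite} if some set $A$ of $\lfloor n/2\rfloor$ vertices satisfies $e(A),e(\overline A)\le\beta n^2$. The third result is from \cite{CKLOT} (Theorems 1.5 and 1.6 of arXiv:1401.4164).

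\begin{theorem}\label{bip}
\begin{enumerate}[(a)]
\item There is $\beta>0$ such that for large $n$, every $\beta$-bipartite regular graph on $n$ vertices of even degree at least $(1/2-\beta)n$ has a Hamilton decomposition.
\item For every $\alpha>0$ there is $\beta>0$ such that the following holds for large $n$. Let $F$ be a $\beta$-bipartite graph on $n$ vertices with $\delta(F)\ge(1/2-\beta)n$. If $F$ has an $r$-factor, where $r$ is even and $n/100\le r\le(1/2-\alpha)n$, then $F$ has $r/2$ edge-disjoint Hamilton cycles.
\end{enumerate}
\end{theorem}

The fourth is from \cite{CKO}.

\begin{theorem}\label{CKO}
Let $1/n\ll\alpha\ll1$. A graph on $n$ vertices with minimum degree $\delta\ge(1/2+\alpha)n$ and maximum degree at most $\delta+\alpha^2n/5$ has at least $(\delta-\alpha n)/2$ edge-disjoint Hamilton cycles.
\end{theorem}

Call a graph $\Gamma$ on $n$ vertices \emph{$(\rho,\eps)$-dense} if $\delta(\Gamma)\ge\rho n$ and $e_\Gamma(X,Y)\ge\rho|X||Y|-\eps n^2$ for all vertex sets $X,Y$. Theorem \ref{KO} yields decompositions into Hamilton paths with common ends. A similar passage from cycles to paths through an auxiliary vertex is used in \cite{GGKO}.

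\begin{lemma}\label{paths}
Let $1/n\ll\xi\ll\gamma$. Suppose that:
\begin{enumerate}[(i)]
\item $K$ is a $(\gamma,\xi)$-dense graph on $n$ vertices, and
\item two nonadjacent vertices $x,y$ have degree $g$, and all other vertices have degree $2g$.
\end{enumerate}
Then $K$ decomposes into $g$ Hamilton paths from $x$ to $y$.
\end{lemma}

\begin{proof}
Note that $g\ge\gamma n$. If $1\le|X|\le g$, then $e(X,\overline X)\ge|X|(g+1-|X|)\ge g$. If $g<|X|\le n/2$, then $e(X,\overline X)\ge g$ by (i). By Menger's theorem there are $g$ edge-disjoint paths from $x$ to $y$, and they use all the edges at $x$ and $y$. Direct them towards $y$ and give the remaining edges an Eulerian orientation. Identifying $x$ and $y$ to one vertex $z$ gives a $g$-regular digraph $D$. It suffices to find a Hamilton decomposition of $D$, and so to show that $D$ is a robust $(\xi,\tau)$-expander for $\tau=\tau(\gamma)$.

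Suppose not, and take $X,Y$ from Fact \ref{sparsepair}. Every edge of $K$ inside $(X\setminus Y)\setminus\{z\}$ is counted by $e_D(X,\overline Y)$. By (i), this forces $|Y\setminus X|=|X\setminus Y|\le\tau n/3$. Hence $(X\cap Y)\setminus\{z\}$ and $(\overline X\cap\overline Y)\setminus\{z\}$ both have at least $\tau n/2$ vertices. Each edge of $K$ between them is counted by $e_D(X,\overline Y)$ or by $e_D(\overline X,Y)$. So there are at most $4\xi n^2$ such edges, contradicting (i).
\end{proof}

\subsection{Expanding factors}

We now show that the factor given by Lemma \ref{round} is usually a robust expander. The main point is the following pair of inequalities.

\begin{lemma}\label{key}
Let $0<\eta<\tau$ and $\nu=\eta^2/6$. Suppose that:
\begin{enumerate}[(i)]
\item $G$ is a digraph on a set $V$ of $n$ vertices with $\delta^\pm(G)\ge\delta$, and
\item $p,q:V\to\mathbb R$, and the weights given by $w(u,v)=\phi(p(u)+q(v))$ for $uv\in E(G)$ and $w(u,v)=0$ otherwise satisfy $w(v,V)=w(V,v)=r$ for all $v$, and
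\item $R$ is an $r$-factor of $G$ with $|e_R(X,Y)-w(X,Y)|\le\nu n^2$ for all $X,Y$, and
\item $R$ is not a robust $(\nu,\tau)$-expander.
\end{enumerate}
Then there are $V_0,U\subseteq V$ with $|V_0|\ge(1-\eta)n$ and $|U|\le n-\delta$ such that, writing $\mu=\min_{u\in V_0}p(u)$, $f(v)=\phi(\mu+q(v))$ and $\theta=\max_{v\in V}f(v)$, we have
\begin{equation}\label{keyineq}
\theta(\delta-\eta n)\le r\le\sum_{v\in U}f(v)+2\eta n .
\end{equation}
\end{lemma}

\begin{proof}
Take $X,Y$ from Fact \ref{sparsepair}. Then $w(X,\overline Y)+w(\overline X,Y)\le\eta^2n^2$. Let $V_0$ consist of the $u\in X$ with $w(u,\overline Y)\le\eta n$ and the $u\in\overline X$ with $w(u,Y)\le\eta n$. Thus $|V_0|\ge(1-\eta)n$. Every edge $uv$ with $u\in V_0$ has weight at least $f(v)$. Summing over the edges which enter a vertex with $f(v)=\theta$ gives the first inequality.

Choose $y\in V_0$ with $p(y)=\mu$. By symmetry assume that $y\in X$. Since $\eta<\tau$, there is a vertex $z\in V_0\setminus X$. Let $U=V\setminus N_G^+(z)$. As $w(y,v)\le f(v)$ for every $v$,
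$$r-\eta n\le w(y,Y)\le\sum_{v\in U}f(v)+\sum_{v\in Y\cap N_G^+(z)}f(v)\le\sum_{v\in U}f(v)+w(z,Y),$$
and $w(z,Y)\le\eta n$.
\end{proof}

If $\delta$ is noticeably larger than $n/2$ and $r$ is linear in $n$, then \eqref{keyineq} is impossible. For $\delta=n/2$ we have to examine the case of near equality.

\begin{lemma}\label{expfactor}
Let $1/n\ll\nu\ll\tau,\eps,\kappa\le1/4$. Suppose that:
\begin{enumerate}[(i)]
\item $G$ is a Dirac graph on $n$ vertices which is not $\eps$-extremal, and
\item $r:=\reg(G)\le(1/2-\kappa)n$.
\end{enumerate}
Then some $r$-factor of $G$ is a robust $(\nu,\tau)$-expander.
\end{lemma}

\begin{proof}
Take $p,w,R$ from Lemma \ref{round} and suppose that $R$ is not a robust $(\nu,\tau)$-expander. Apply Lemma \ref{key} with $q=p$, $\delta=n/2$ and $\eta=\sqrt{6\nu}$. We get
\begin{equation}\label{tight}
\theta n/2-\eta n\le r\le\sum_{v\in U}f(v)+2\eta n\le\theta n/2+2\eta n .
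\end{equation}
By \eqref{kat} and (ii), $1/3\le\theta\le1-\kappa$. Hence $\theta=\mu+M$, where $M=\max_vp(v)$.

Let $T=\{v:p(v)\ge M-\sqrt\eta\}$. Outside $T$ we have $f\le\theta-\sqrt\eta$, so
$$\theta n/2-3\eta n\le\sum_{v\in U}f(v)\le(\theta-\sqrt\eta)n/2+\sqrt\eta\,|T| .$$
Thus $|T|\ge n/2-3\sqrt\eta n$. By (i), $e(T)\ge\eps n^2/2$, and so some $v\in T$ has at least $\eps n/2$ neighbors in $T\cap V_0$.

Put $\sigma=\min\{\kappa,M-\mu\}\ge0$. Every edge from $v$ to $V_0$ has weight at least $\theta-\sqrt\eta$. Every edge from $v$ to $T$ has weight at least $\phi(2M-2\sqrt\eta)\ge\theta+\sigma-2\sqrt\eta$. Therefore
$$r\ge(\theta-2\sqrt\eta)(1/2-\eta)n+\sigma\eps n/2 .$$
Together with \eqref{tight} this gives $\sigma\le3\sqrt\eta/\eps<\kappa$, so $\sigma=M-\mu$. Consequently every edge inside $V_0$ has weight at least $\phi(2\mu)=\theta-\sigma$, and
$$(\theta-\sigma)\big(e(G)-\eta n^2\big)\le rn/2\le\theta n^2/4+\eta n^2 .$$
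It follows that $e(G)\le(1/4+\eta^{1/3})n^2$. Now Lemma \ref{fewedges} contradicts (ii).
\end{proof}

\subsection{Edge-connected factors}

When $r$ is close to $n/2$ there need not be an expanding $r$-factor. The next lemma supplies a factor to which Theorem \ref{decomp} applies.

\begin{lemma}\label{connfactor}
Let $\kappa=10^{-4}$ and let $n$ be sufficiently large. Suppose that:
\begin{enumerate}[(i)]
\item $G$ is a Dirac graph on $n$ vertices, and
\item $G$ has an $r$-factor, where $r\ge(1/2-\kappa)n$ is even.
\end{enumerate}
Then $G$ has an $r$-edge-connected $r$-factor.
\end{lemma}

\begin{proof}
We repeatedly use that a graph of minimum degree at least $r$ satisfies
\begin{equation}\label{cut}
e(X,\overline X)\ge|X|(r+1-|X|)\quad\text{for every }X .
\end{equation}
In particular, both sides of a cut with fewer than $r$ edges have more than $r$ vertices.

Choose an $r$-factor $R$ whose edge-connectivity $\lambda$ is maximum and which, subject to this, has as few minimum cuts as possible. Suppose that $\lambda<r$. All cuts of $R$ have even size, so $\lambda\le r-2$. Fix a minimum cut, with \emph{sides} $A$ and $B$. Then $|A|,|B|\ge r+1$, so $k:=\lceil n/2\rceil-r\ge1$. The graph $L=G-E(R)$ has minimum degree at least $k$.

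Let $c(v)$ be the number of $R$-neighbors of $v$ on the other side. Since the cut is minimum, $c(v)\le r/2$. Each side has at most $n-r-1\le r+2k-1$ vertices, and so
\begin{equation}\label{miss}
v\text{ is $R$-adjacent to all but at most }2k-2+c(v)\le2\kappa n+c(v)\text{ other vertices of its side.}
\end{equation}
Call two distinct vertices on the same side \emph{joinable} if they are the ends of a path within that side whose edges alternate between $R$ and $L$, with the first and last edges in $R$. For example, $R$-adjacent vertices on the same side are joinable.

\step{Claim.} \emph{There are disjoint edges $ab,a'b'\in E(L)$ such that $a,a'\in A$ are joinable and $b,b'\in B$ are joinable.}

\medskip
We first derive a contradiction from the claim. The two edges and two shortest joining paths form an alternating cycle. Exchanging its $R$-edges and $L$-edges gives an $r$-factor $R'$. The edges of $R'$ between $A$ and $B$ are those of $R$ together with $ab$ and $a'b'$. Since the paths were shortest, $aa',bb'\notin E(R')$.

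Write $\partial X$ for the set of edges of $R'$ leaving $X$, so that $|\partial A|=\lambda+2$. Let $(A',B')$ be a cut of $R'$ with at most $\lambda$ edges. Each of the four intersections of $A$ or $B$ with $A'$ or $B'$ is left by at most $2\lambda+2\le2r-2$ edges. By \eqref{cut}, it has at most $2$ or at least $r-1$ vertices. At most two of the intersections are large, and each of $A,B,A',B'$ contains a large one. So after renaming $A'$ and $B'$, the nonempty set $U=A\triangle A'$ has at most four vertices. As $\partial U=\partial A\triangle\partial A'$ has at most $2r-2$ edges, \eqref{cut} gives $|U|\le2$.

Suppose that $U=\{u,v\}$. Then $|\partial U|=2r-2$, so $uv\in E(R')$ and $\partial A\subseteq\partial U$. Thus $u$ and $v$ lie on the same side, and $U$ meets both $ab$ and $a'b'$. So $uv$ is $aa'$ or $bb'$, which is impossible. Hence $U=\{u\}$, and
$$e_{R'}(A',B')\ge(\lambda+2)+r-2(c(u)+1)=e_R(A',B')\ge\lambda .$$
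So every cut of $R'$ with at most $\lambda$ edges has exactly $\lambda$ edges and is a minimum cut of $R$ other than $(A,B)$. This contradicts the choice of $R$.

\step{Proof of the claim for $k=1$.} Here $|A|=|B|=r+1$, so we can choose three vertices with $c(v)=0$ on each side. Each of them is $R$-adjacent to the rest of its side, and so has an $L$-neighbor $\ell(v)$ on the other side. Of the nine pairs $(a,b)\in A\times B$ of chosen vertices, at most six satisfy $\ell(a)=b$ or $\ell(b)=a$. For any other pair, the edges $a\ell(a)$ and $\ell(b)b$ are as required.

\step{Proof of the claim for $k\ge2$.} Call $v$ \emph{light} if $c(v)\le\sqrt n$. All but at most $\sqrt n$ vertices on each side are light. By \eqref{miss}, a light vertex is $R$-adjacent to all but at most $3\kappa n$ vertices of its side. Call $x$ \emph{flexible} if its side contains a matching of at least $4\kappa n$ edges $uv\in E(L)$ with $xu\in E(R)$ and $v$ light. Such a matching avoids $x$.

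A flexible vertex $x$ is joinable to every other light vertex $x'$ of its side, by a path $xuvx'$. It is also joinable to every other flexible vertex $x'$ of its side, by a path $xuvv'u'x'$. Indeed, choose $uv$ from the matching of $x$ so that it avoids $x'$, and then $u'v'$ from the matching of $x'$ so that it avoids $x,u,v$ and $vv'\in E(R)$.

Now let $x\in A$ be a vertex which is not flexible, and let $y\in B$ be arbitrary. We show that $N_R(x)\cap A$ contains
\begin{itemize}
\item[($\alpha$)] at least $(r-c(x)+c(y))/2-27\kappa n\ge r/5$ light vertices with an $L$-neighbor in $B$, and
\item[($\beta$)] at least $c(y)-36\kappa n$ light vertices with an $L$-neighbor in $B\setminus\{y\}$.
\end{itemize}
Let $S$ consist of the vertices of a maximal matching as in the definition of flexibility, together with the vertices of $A\setminus\{x\}$ which are not light. Then $|S|\le9\kappa n$. The set $Y=(N_R(x)\cap A)\setminus S$ has at least $r-c(x)-|S|$ vertices, all light. By maximality, all their $L$-neighbors in $A$ lie in $S$. Counting the edges of the cut gives $\sum_{v\in S}c(v)\le\lambda-c(x)-c(y)+|S|+1$. Hence, by \eqref{miss},
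$$e_L(Y,S)\le(2k-1)|S|+\big(r-c(x)-c(y)\big),$$
and the last term is nonnegative. A vertex of $Y$ with no $L$-neighbor in $B$ has at least $k$ in $S$, so there are at most $2|S|+(r-c(x)-c(y))/2$ such vertices. A vertex of $Y$ with no $L$-neighbor in $B\setminus\{y\}$ has at least $k-1$ in $S$, so there are at most $3|S|+r-c(x)-c(y)$ of these. This proves ($\alpha$) and ($\beta$). They also hold with the sides exchanged.

\step{Case I:} \emph{all vertices of one side, say $B$, are flexible.} Then any two vertices of $B$ are joinable. For each vertex $z$, the graph $G-z$ has minimum degree at least $\lfloor(n-1)/2\rfloor$, so every cut in it has at least $\lfloor(n-1)/2\rfloor>\lambda$ edges. Thus no single vertex covers the edges of $L$ between $A$ and $B$, and there are two disjoint such edges $ab,a'b'$ with $a,a'\in A$.

Suppose that the claim fails. If $a$ is not flexible, then ($\alpha$) gives at least $r/5$ light $R$-neighbors of $a$ in $A$ with an $L$-neighbor in $B$. That $L$-neighbor must be $b$, since otherwise the claim holds. So either $a$ is flexible or $b$ has at least $r/5$ light $L$-neighbors in $A$. The same is true for $a'$ and $b'$. In each of the four combinations, some $L$-neighbor of $b$ in $A$ is joinable to some $L$-neighbor of $b'$; when both are chosen among the light ones, we take them $R$-adjacent. So the claim holds after all.

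\step{Case II:} \emph{both sides contain a vertex which is not flexible.} Among such vertices, choose $x\in A$ and $y\in B$ with $c(x)$ and $c(y)$ maximum, and put $s=c(x)+c(y)$. We will define sets $P\subseteq A$ and $Q\subseteq B$ of light vertices, and for each $v\in P\cup Q$ an $L$-neighbor $\ell(v)$ on the other side. Pick $a\in P$ and $b\in Q$ independently and uniformly. It is enough to show that with positive probability $a$ is joinable to $\ell(b)$ and $b$ is joinable to $\ell(a)$. (Joinable vertices are distinct, so the two edges are then disjoint.)

Suppose first that $s\le0.9r$. Let $P$ and $Q$ consist of all light vertices with an $L$-neighbor on the other side, and choose $\ell$ arbitrarily. By ($\alpha$), $|P|,|Q|\ge r/5$. Condition on $b$. If $\ell(b)$ is flexible, then it is joinable to all but at most one vertex of $P$. Otherwise $c(\ell(b))\le c(x)$. Then by ($\alpha$) and \eqref{miss}, $\ell(b)$ is $R$-adjacent to at least $(r-c(x)+c(y))/2-27\kappa n$ vertices of $P$, and to all but at most $c(x)+3\kappa n$ of them. In both cases, $a$ fails to be joinable to $\ell(b)$ with probability at most
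$$\frac{c(x)+3\kappa n}{(r+s)/2-24\kappa n}.$$
The same bound with $c(y)$ in the numerator holds for $b$ and $\ell(a)$. The two bounds sum to less than $1$, because $(r-s)/2\ge r/20>30\kappa n$.

Finally suppose that $s>0.9r$. Then $c(x),c(y)>0.4r$, and every other vertex has $c(v)\le\lambda-s+2<0.1r$. Let $P$ and $Q$ consist of the light vertices with an $L$-neighbor $\ell(v)\notin\{x,y\}$ on the other side. By ($\beta$), $|P|,|Q|\ge r/3$. By \eqref{miss}, each $\ell(v)$ is $R$-adjacent to all but at most $0.1r+3\kappa n<r/6$ vertices of its side. So each of the two failure probabilities is less than $1/2$.
\end{proof}

\subsection{Rotations}

A sequence of linear forests on subsets of an $n$-element set is \emph{$\eps$-sparse} if each forest has at most $\eps n$ vertices and each vertex lies in at most $\eps n$ forests. The next lemma inserts such forests into given Hamilton cycles. As in \cite{FK,CKO,FKS}, the repairs are made by P\'osa rotations \cite{Posa} with edges from a reserved graph.

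\begin{lemma}\label{insert}
Let $1/n\ll\eps\ll\rho$. Suppose that:
\begin{enumerate}[(i)]
\item $\Gamma$ is a $(\rho,\eps)$-dense graph on a set $V$ of $n$ vertices, and
\item $\mathcal C$ is a union of $k$ edge-disjoint Hamilton cycles on $V$ and shares no edge with $\Gamma$, and
\item $F_1,\dots,F_k$ is an $\eps$-sparse sequence of linear forests on subsets of $V$.
\end{enumerate}
Then there are edge-disjoint $H_1,\dots,H_k\subseteq\Gamma\cup\mathcal C$ such that $H_i$ completes $F_i$ on $V$ for each $i$, and $\mathcal C\triangle\bigcup_iH_i$ has maximum degree at most $5\sqrt\eps n$.
\end{lemma}

\begin{proof}
Label the cycles $C_1,\dots,C_k$ in a uniformly random order. Let $Z_i$ consist of $V(F_i)$ and its neighbors on $C_i$. For fixed $v$ and $i$, at most $\eps n$ of the cycles have an edge from $v$ to $V(F_i)$. So the expected number of $i$ for which $C_i$ has such an edge is at most $\eps n$. By Lemma \ref{conc}(b), we can fix an order in which every vertex lies in at most $3\eps n$ of the sets $Z_i$.

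Delete from $C_i$ all edges meeting $V(F_i)$ and add $F_i$. If $F_i$ is nonempty, we obtain disjoint paths, possibly trivial, which cover $V$ and have all their ends in $Z_i$. Join them into a Hamilton cycle by \emph{dummy} edges. Over all $i$, each vertex lies in at most $6\eps n$ dummy edges, so there are at most $3\eps n^2$ of them.

We remove the dummy edges one at a time. Each step changes one cycle. It deletes a dummy edge and two further edges outside $F_i$, whose four ends we call \emph{pivots}. It adds three previously unused edges of $\Gamma$, forming a matching on the same six vertices. A vertex which has been a pivot at least $\sqrt\eps n$ times is \emph{retired}, and is never a pivot again. Thus at most $12\sqrt\eps n$ vertices are ever retired, each vertex takes part in at most $2\sqrt\eps n$ steps, and at most $9\eps n^2$ edges of $\Gamma$ are used.

To perform a step, write the current $i$th cycle as $v_1v_2\dots v_n$, where $v_nv_1$ is a dummy edge. Consider the indices $3\le j\le n-2$ for which none of $v_{j-1},v_j,v_{j+1}$ is retired or lies in $F_i$. Let $S$ be the set of those for which $v_1v_j$ is an unused edge of $\Gamma$, and define $T$ in the same way for $v_n$. Then $|S|,|T|\ge\rho n/2$. Comparing the medians of $S$ and $T$, we find $S'\subseteq S$ and $T'\subseteq T$ of size at least $\rho n/5$ for which one of the following holds.
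\begin{enumerate}[(a)]
\item $s+2\le t$ for all $s\in S'$ and $t\in T'$. By (i), there is an unused edge $v_{s-1}v_{t+1}$ of $\Gamma$ with $s\in S'$ and $t\in T'$. The new cycle is
$$v_1\dots v_{s-1}\,v_{t+1}\dots v_n\,v_t\dots v_s\,v_1 .$$
\item $t+2\le s$ for all $s\in S'$ and $t\in T'$. By (i), there is an unused edge $v_{t-1}v_{s-1}$ of $\Gamma$ with $s\in S'$ and $t\in T'$. The new cycle is
$$v_1\dots v_{t-1}\,v_{s-1}\dots v_t\,v_n\dots v_s\,v_1 .$$
\end{enumerate}
When no dummy edges remain, let $H_i$ be the $i$th cycle without the edges of $F_i$. At each vertex, at most $6\eps n$ edges were deleted at the start, and at most $4\sqrt\eps n$ were added or deleted later.
\end{proof}

\subsection{Completing linear forests}

Let $U_1,U_2$ be disjoint sets. A linear forest $J$, which may also have vertices outside $U_1\cup U_2$, \emph{links} $U_1$ and $U_2$ if all its leaves lie in $U_1\cup U_2$ and the number of its paths with one end in each set is positive and even. A \emph{trace} of $J$ on $U_j$ is a linear forest with vertex set $V(J)\cap U_j$ in which every vertex has the same degree as in $J$. The following fact lets us treat the two sets one after the other. It is a version of the fictive edges of \cite{CKLOT}.

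\begin{fact}\label{glue}
If $J$ links $U_1$ and $U_2$, then it has a trace $J'$ on $U_1$ with the following property. For every $H'$ which completes $J'$ on $U_1$, there is a trace $J''$ of $J$ on $U_2$ such that, whenever $H''$ completes $J''$ on $U_2$, the graph $H'+H''$ completes $J$ on $U_1\cup U_2\cup V(J)$.
\end{fact}

\begin{proof}
Pair two leaves in $U_1$ if they are the ends of one path of $J$. Pair the other leaves in $U_1$ arbitrarily; this creates at least one \emph{artificial} pair. Let $J'$ be any trace whose paths join these pairs. If $H'$ completes $J'$, then $H'+J$ has maximum degree two, and every vertex of $U_1$ has degree two in it. A cycle in $H'+J$ would give a cycle in $H'+J'$ which avoids the artificial pairs, and this is impossible. So $H'+J$ is a linear forest whose leaves are the leaves of $J$ in $U_2$. Let $J''$ be any trace which pairs these leaves as $H'+J$ does. Replacing the paths of $J''$ in the cycle $H''+J''$ by those of $H'+J$ gives the required cycle.
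\end{proof}

The next lemma is the main ingredient of Theorem \ref{decomp}. Theorem \ref{KO} gives no control over which edges end up in the same cycle. We get around this by arranging that the unfinished cycles need only Hamilton paths with the same two ends, so that it does not matter which path goes to which cycle. The idea of first covering all leftover edges outside the parts used at the end comes from iterative absorption \cite{KKO}.

\begin{lemma}\label{complete}
Let $1/n\ll\eps\ll1$. Suppose that:
\begin{enumerate}[(i)]
\item $H$ is a graph on a set $V$ of $n$ vertices with $\delta(H)\ge(1-\eps)n$, and
\item $F_1,\dots,F_m$ is an $\eps$-sparse sequence of linear forests on subsets of $V$, and the multigraph $H+F_1+\dots+F_m$ is $2m$-regular, and
\item $V$ has a partition $V_1\cup V_2$ such that each $V_j$ has at least $n/3$ vertices and is disjoint from at least $n/300$ of the forests.
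\end{enumerate}
Then $H$ decomposes into $H_1,\dots,H_m$ such that $H_i$ completes $F_i$ on $V$ for every $i$.
\end{lemma}

\begin{proof}
Let $\gamma=1/1000$ and $g=\lceil\gamma n\rceil$, and choose constants with $\eps\ll\rho\ll\eta\ll\gamma$. Choose disjoint sets of indices $I_0,I_1,I_2$ of size $g$ such that $F_i$ avoids $V_j$ whenever $j\in\{1,2\}$ and $i\in I_j$. Put $I=I_0\cup I_1\cup I_2$.

\step{Step 1: reserving edges.} Fix distinct $x_j,y_j\in V_j$ for $j=1,2$, and let $Z$ be the set of these four vertices. If $x_1y_1$ or $x_2y_2$ is an edge of $H$, move it to a forest $F_i$ with $i\notin I$ which avoids $Z$. After doubling $\eps$, we may therefore assume that neither is an edge of $H$.

For $j\in\{1,2\}$ and $i\in I_j$, greedily choose $u_i,v_i\in V_{3-j}\setminus(Z\cup V(F_i))$ with $x_ju_i,y_jv_i\in E(H)$, so that all these $4g$ vertices are distinct. Let $E^*$ be the set of the $4g$ edges $x_ju_i,y_jv_i$.

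Independently put each edge of $H-E^*$ into at most one of three graphs $\Gamma_0,\Gamma_1,\Gamma_2$. Every edge goes to $\Gamma_0$ with probability $2\rho$. An edge inside $V_j$ goes to $\Gamma_j$ with probability $(g-\eta n)/|V_j|$ if it meets $Z$, and with probability $(2g-\eta n)/|V_j|$ otherwise. These last two probabilities exceed $1.4\gamma$. By Lemma \ref{conc}(a), we can fix an outcome in which
\begin{itemize}
\item $\Gamma_0$ is $(\rho,\eps)$-dense on $V$ and has maximum degree at most $3\rho n$;
\item $\Gamma_j$ is $(\gamma,\eps)$-dense on $V_j$ for $j=1,2$;
\item all degrees of $E^*\cup\Gamma_1\cup\Gamma_2$ are $2g-\eta n\pm\eps n$.
\end{itemize}
The graph $H[V_j]-\Gamma_0-\Gamma_j$ has minimum degree at least $|V_j|-2g$. By repeated use of Dirac's theorem, it contains a union $\mathcal C_j$ of $2g$ edge-disjoint Hamilton cycles on $V_j$.

\step{Step 2: the forests with $i\notin I$.} After we remove $E^*,\Gamma_0,\Gamma_1,\Gamma_2,\mathcal C_1,\mathcal C_2$ from $H$, all degrees are $2m-6g+\eta n\pm4\rho n$. By Theorem \ref{CKO} with $\alpha=\eta/2$, this graph contains a union $\mathcal C_0$ of $m-3g$ edge-disjoint Hamilton cycles. Lemma \ref{insert}, applied to $\Gamma_0$ and $\mathcal C_0$, gives the graphs $H_i$ for all $i\notin I$.

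Let $L$ consist of the edges of $H-E^*$ between $V_1$ and $V_2$ which are in none of these $H_i$. Then
$$\Delta(L)\le(\eta+4\rho+3\rho+5\sqrt\eps)n\le2\eta n,\qquad e(L)\ge e_{\Gamma_0}(V_1,V_2)-5\sqrt\eps n^2\ge\rho n^2/5 .$$

\step{Step 3: distributing $L$.} For each $i\in I_0$ in turn, add one or two unused edges of $L$ to $F_i$ as new components, so that the forest has an even number of edges between $V_1$ and $V_2$. This is possible by the lower bound on $e(L)$. The multigraph in (ii) has an even number of edges between $V_1$ and $V_2$. So do the cycles from Step 2, the set $E^*$, and the forests with $i\in I_1\cup I_2$. Hence an even number of edges of $L$ remain.

Split these edges into pairs arbitrarily. Add the pairs one at a time, each to a forest with index in $I_0$ which currently has fewer than $\sqrt\eta n$ vertices and avoids the vertices of the pair. These forests always have at most $3\eta n^2$ vertices in total, and each vertex is in at most $3\eta n$ of them. So at most $3\sqrt\eta n+12\eta n<g$ indices are excluded at any time. We obtain linear forests $J_i\supseteq F_i$, $i\in I_0$, which together contain $L$, and each of which links $V_1$ and $V_2$.

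\step{Step 4: the forests with $i\in I$.} For $i\in I_0$, let $J_i'$ be the trace of $J_i$ on $V_1$ given by Fact \ref{glue}. The $2g$ forests $J_i'$ ($i\in I_0$) and $F_i+u_iv_i$ ($i\in I_2$) form a $4\sqrt\eta$-sparse sequence on $V_1$. Complete them on $V_1$ by Lemma \ref{insert}, using $\Gamma_1$ and $\mathcal C_1$. Fact \ref{glue} now gives traces $J_i''$ on $V_2$. In the same way, use $\Gamma_2$ and $\mathcal C_2$ to complete $J_i''$ ($i\in I_0$) and $F_i+u_iv_i$ ($i\in I_1$) on $V_2$.

For $i\in I_0$ this completes $J_i$, and hence $F_i$, on $V$. For $j\in\{1,2\}$ and $i\in I_j$, replace the auxiliary edge $u_iv_i$ by $x_ju_i$ and $y_jv_i$. This gives a path $P_i\supseteq F_i$ from $x_j$ to $y_j$ whose interior is exactly $V_{3-j}$.

\step{Step 5: the remaining edges.} We have used all the forests and all edges between $V_1$ and $V_2$. Let $K_j$ be the graph of unused edges of $H$ inside $V_j$. By (ii), the vertices $x_j,y_j$ have degree $g$ in $K_j$ and all other vertices of $V_j$ have degree $2g$. Only Step 4 used edges of $\Gamma_j$, and it used at most $10\eta^{1/4}|V_j|$ of them at each vertex. So $K_j$ is $(\gamma,11\eta^{1/4})$-dense. By Lemma \ref{paths}, it decomposes into $g$ Hamilton paths of $V_j$ from $x_j$ to $y_j$. Adding one of them to each $P_i$ with $i\in I_j$ finishes the decomposition.
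\end{proof}

Finally, we recall a standard consequence of K\"onig's edge-coloring theorem. It follows by exchanging two colors along alternating paths.

\begin{fact}\label{konig}
A bipartite graph of maximum degree at most $k$ decomposes into $k$ matchings whose sizes differ by at most one.
\end{fact}

\section{Decomposing regular graphs into Hamilton cycles}

Here we prove Theorem \ref{decomp}. As in \cite{CKLOT}, we first split the edges outside the two near-cliques into path systems, one for each Hamilton cycle.

\begin{proof}[Proof of Theorem \ref{decomp}]
A Hamilton cycle has at least two edges in every cut, so the condition is necessary. Assume now that $R$ is $r$-edge-connected, and write $r=2m$. Let $\tau=\tau(1/3)$ be given by Theorem \ref{KO}, and choose $1/n\ll\kappa\ll\nu\ll\eps\ll\tau$.

If $R$ is a robust $(\nu,\tau)$-expander, apply Theorem \ref{KO}. If $R$ is $\eps$-extremal, then it is $2\eps$-bipartite, since $e(\overline A)-e(A)=r(|\overline A|-|A|)/2$ for every set $A$. In this case apply Theorem \ref{bip}(a). By Lemma \ref{tri}, we may therefore assume that $V(R)$ has a partition $A\cup B$ with $|A|=\lfloor n/2\rfloor$ and $e(A,B)\le\eps n^2$.

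As long as some vertex has more than $m$ neighbors on the other side, move it there. Each move decreases $e(A,B)$. By \eqref{cut}, a side with at least $n/4$ vertices has at least $r-4\eps n$ vertices, so both sides keep at least $(1/2-5\eps)n$ vertices throughout. At the end, the bipartite graph $C$ of edges between $A$ and $B$ satisfies
$$\Delta(C)\le m,\qquad 2m\le e(C)\le\eps n^2,\qquad e(C)\text{ is even}.$$
Let $W=\{v:d_C(v)>\sqrt\eps n\}$, $A'=A\setminus W$ and $B'=B\setminus W$. Then $|W|\le2\sqrt\eps n$. Call an edge of $R$ \emph{exceptional} if it lies neither inside $A'$ nor inside $B'$. Each vertex outside $W$ is in at most $3\sqrt\eps n$ exceptional edges. Hence
\begin{equation}\label{cliques}
\delta(R[A'])\ge|A'|-4\sqrt\eps n,\qquad\delta(R[B'])\ge|B'|-4\sqrt\eps n .
\end{equation}
We will partition the exceptional edges into linear forests $J_1,\dots,J_m$. Call a linear forest \emph{good} if it has an even number of edges of $C$ and at least one path with one end in $A$ and the other in $B$.

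\step{Step 1: the edges of $C$.} By Fact \ref{konig}, $C$ decomposes into $m$ matchings whose sizes differ by at most one. Each has between $2$ and $5\eps n$ edges. Put $k=\lfloor m/4\rfloor$. Some $2k$ of the matchings have the same size $s$; let $C'$ be their union.

Split every $w\in W$ into two copies and share its edges in $C'$ between them, so that each copy gets at most $k$ edges and the first copy gets all the edges going to $W$. The resulting bipartite graph has maximum degree at most $k$, so it decomposes into $k$ matchings of size $2s$. In $C'$, each of these becomes a graph of maximum degree at most two, in which the vertices outside $W$ have degree at most one and the edges inside $W$ are disjoint. Such a graph is a linear forest, and it splits into two matchings of size $s$. We may therefore assume that our $2k$ matchings come in $k$ \emph{main pairs}, and that the union of each main pair is a linear forest.

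Among the other matchings, those of odd size all have the same size, which is at least three. Their number is even, as $e(C)$ is even. Pair them up too.

In every pair, name one matching the \emph{donor}. In a main pair, the donor keeps two edges and gives the rest to its partner. The partner becomes a linear forest with $s$ old and $s-2$ new edges. Old and new edges alternate along its paths, so one of its paths has odd length, and it is good. In any other pair, the donor gives away one edge. This edge meets at most two edges of the partner, so the partner again becomes a good linear forest. The donors and the unpaired matchings are now nonempty matchings of even size.

We have obtained $m$ good forests $J_1,\dots,J_m$, each with at most $10\eps n$ edges. Call the $k$ donors of the main pairs \emph{small}. The choice of the donor and of the edges it keeps was arbitrary. So by redoing the transfer in at most one pair, we can make any given edge of $C$ lie in a forest which is a matching.

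\step{Step 2: the edges inside $W\cap A$ and inside $W\cap B$.} Say that such an edge \emph{clashes} with a small forest if it joins the two edges of that forest. Two distinct such edges clash with at most two common small forests. Indeed, they would have to lie on different sides, and the forest would be a perfect matching between them. Hence at most one edge $uv$ clashes with more than $2k/3$ small forests.

Suppose that such an edge $uv$ exists. Then some edge $f$ of $C$ avoids both $u$ and $v$. For otherwise $e(C)=2m$ and $d_C(u)=d_C(v)=m$, and moving $u$ and $v$ to the other side would give a cut with $2m-2$ edges. Arrange that $f$ lies in a forest which is a matching, and add $uv$ to it. This forest remains good, since $f$ is one of its components. We add nothing more to it in this step. No other small forest has changed.

Add the remaining edges one at a time, each to a small forest with which it does not clash, so that the edges added to any one forest are disjoint. There are always at least $k/3-1-2|W|>0$ choices. The two original edges of such a forest lie in different paths afterwards, so it remains a good linear forest.

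\step{Step 3: splitting $A'$ and $B'$.} Take uniformly random partitions $A'=V_1\cup V_2$ and $B'=V_3\cup V_4$. Each $w\in W\cap A$ has at least $m-|W|$ neighbors in $A'$. So by Lemma \ref{conc}(a), with probability $1-o(1)$ each of $V_1,V_2$ contains at least $|A'|/3$ vertices and at least $m/3$ neighbors of every $w\in W\cap A$. The same holds for $B$.

A small forest has at most two vertices in each of $A'$ and $B'$, so it avoids a given $V_j$ with probability at least $1/4$. A vertex outside $W$ lies in at most $\sqrt\eps n$ forests so far. Thus the number of small forests avoiding $V_j$ has mean at least $k/4$ and variance at most $3\sqrt\eps nk$. By Chebyshev's inequality, we can fix partitions as above for which each $V_j$ is avoided by at least $k/5$ forests. Choose disjoint sets of indices $I_1,\dots,I_4$ of size $\lfloor k/20\rfloor$ such that $J_i$ avoids $V_j$ for all $i\in I_j$. Note that $\lfloor k/20\rfloor\ge\max\{|A'|,|B'|\}/300$.

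\step{Step 4: the remaining edges at $W$.} These join $W\cap A$ to $A'$ or $W\cap B$ to $B'$. We add each of them to a forest which does not yet contain its end outside $W$, and we keep all degrees at most two. This keeps the forests good. At all times, each forest has at most $20\eps n+3|W|\le7\sqrt\eps n$ vertices, and each vertex outside $W$ lies in at most $3\sqrt\eps n$ forests.

Treat the vertices $w\in W$ in turn. By symmetry, let $w\in A$. Give $J_i$ exactly $2-d_{J_i}(w)$ \emph{slots}. As $R$ is $2m$-regular, the number of slots equals the number of edges from $w$ to $A'$. First fill the slots with $i\in I_1$ by edges to $V_2$, and those with $i\in I_2$ by edges to $V_1$. There are at most $m/20$ such slots, so this can be done greedily. At least $m/2$ slots remain, and equally many edges. Each slot is forbidden for at most $7\sqrt\eps n$ edges, and each edge is forbidden for at most $6\sqrt\eps n$ slots. By Hall's theorem, the edges can be matched to the slots.

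\step{Step 5: completing the forests.} Now $J_1,\dots,J_m$ partition the exceptional edges. Every vertex of $W$ has degree two in every $J_i$. Since $J_i$ is good, it links $A'$ and $B'$. Moreover, $J_i$ still avoids $V_j$ for $i\in I_j$.

Let $J_i'$ be the trace of $J_i$ on $A'$ given by Fact \ref{glue}. These traces form a $20\sqrt\eps$-sparse sequence on $A'$, and $R[A']+J_1'+\dots+J_m'$ is $2m$-regular. By \eqref{cliques} and Step 3, Lemma \ref{complete} applies with $20\sqrt\eps$ in place of $\eps$. It decomposes $R[A']$ into graphs $H_i'$ completing $J_i'$. Fact \ref{glue} then gives traces $J_i''$ on $B'$, and in the same way $R[B']$ decomposes into graphs $H_i''$ completing them. The cycles $J_i+H_i'+H_i''$ form a Hamilton decomposition of $R$.
\end{proof}

\section{Packing Hamilton cycles in Dirac graphs}

\begin{proof}[Proof of Theorem \ref{main}]
Fix $\kappa\le10^{-4}$ for which Theorem \ref{decomp} holds. Let $\beta$ be given by Theorem \ref{bip}(b) for $\alpha=\kappa$, and let $\tau=\tau(1/5)$; we may assume that $\tau\le1/4$. Choose $1/n\ll\nu\ll\eps\ll\beta,\kappa,\tau$. Let $G$ be a Dirac graph on $n$ vertices and put $r=\reg(G)$. By \eqref{kat}, $r\ge n/5$.

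\step{Case I:} $r\ge(1/2-\kappa)n$. By Lemma \ref{connfactor}, $G$ has an $r$-edge-connected $r$-factor. By Theorem \ref{decomp}, this factor decomposes into $r/2$ Hamilton cycles.

\step{Case II:} $r<(1/2-\kappa)n$ and $G$ is not $\eps$-extremal. By Lemma \ref{expfactor}, some $r$-factor of $G$ is a robust $(\nu,\tau)$-expander. By Theorem \ref{KO}, it decomposes into $r/2$ Hamilton cycles.

\step{Case III:} $r<(1/2-\kappa)n$ and $G$ is $\eps$-extremal. Take $A$ with $|A|=\lfloor n/2\rfloor$ and $e_G(A)\le\eps n^2$, and let $B=\overline A$. Since $e_G(A,B)\ge|A|n/2-2\eps n^2$, at most $3\eps n^2$ pairs in $A\times B$ are nonadjacent. Let $W$ be the set of vertices which lie in more than $\sqrt\eps n$ such pairs, so that $|W|\le6\sqrt\eps n$.

Let $R$ be any $r$-factor of $G$. Then $e_R(B)=e_R(A)+r(|B|-|A|)/2\le2\eps n^2$. Let $F\subseteq G$ consist of $R$, all edges between $A$ and $B$, and all edges meeting $W$. Then $F$ is $7\sqrt\eps$-bipartite, has an $r$-factor, and satisfies $\delta(F)\ge(1/2-2\sqrt\eps)n$. By Theorem \ref{bip}(b), it contains $r/2$ edge-disjoint Hamilton cycles.
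\end{proof}

\section{Packing Hamilton cycles in digraphs}

\begin{proof}[Proof of Theorem \ref{directed}]
Let $G^*$ be the bipartite graph on two copies of $V(G)$ in which the first copy of $u$ is joined to the second copy of $v$ whenever $uv\in E(G)$. The $r$-factors of $G^*$ correspond to those of $G$. By Hall's theorem, we can keep removing perfect matchings from $G^*$ while its minimum degree is at least $n/2$. Hence $r:=\mathrm{reg}(G)\ge\eps n$.

Let $\tau=\tau(\eps)$, choose $1/n\ll\eta\ll\eps,\tau$, and put $\nu=\eta^2/6$. Apply Lemma \ref{round} to $G^*$, and let $p$ and $q$ be the restrictions of the resulting function to the two copies of $V(G)$. We obtain an $r$-factor $R$ of $G$ for which assumptions (i)--(iii) of Lemma \ref{key} hold with $\delta=(1/2+\eps)n$. If $R$ is not a robust $(\nu,\tau)$-expander, then \eqref{keyineq} gives
$$\theta(1/2+\eps-\eta)n\le r\le\theta(1/2-\eps)n+2\eta n$$
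for some $\theta\in[0,1]$. The second inequality implies $\theta\ge\eps$, and the two together imply $2\eps\theta\le3\eta$. This contradicts $\eta\ll\eps$. So $R$ is a robust $(\nu,\tau)$-expander, and Theorem \ref{KO} decomposes it into $r$ Hamilton cycles.
\end{proof}

\section{Concluding remarks}

We have proved Conjecture \ref{conj} for all $n\ge n_0$. The value of $n_0$ is very large, because the proof of Theorem \ref{KO} uses the regularity lemma, and our argument says nothing about smaller graphs. A proof for every $n$ would in particular give Hamilton decompositions of all regular Dirac graphs of even degree, which \cite{CKLOT} also provides only for large $n$.

The constant $\kappa$ in Theorem \ref{decomp} is small, and we have not tried to optimize it. It would be interesting to find the infimum of those $c$ for which every large $r$-edge-connected $r$-regular graph of even degree $r\ge cn$ has a Hamilton decomposition. Theorem \ref{decomp} shows that it is less than $1/2$.

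Finally, we do not know whether Theorem \ref{directed} remains true under the condition $\delta^\pm(G)\ge n/2$. Lemmas \ref{round} and \ref{key} still apply there, but one would need directed analogues of Theorems \ref{decomp} and \ref{bip}.

\end{document}
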